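\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\Ex}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\DSBS}{\mathrm{DSBS}}
\newcommand{\GNIS}{\textsc{Gap-Non-Int-Sim}}

\title{Decidability of Non-Interactive Simulation\\ for Any Number of Players}
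\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In non-interactive simulation, $k$ players observe their own components of i.i.d.\ samples from a source $\mu$, and try to produce outputs with a prescribed joint law without communicating. Ghazi, Kamath and Sudan proved that the gap version of this problem is decidable for two players with binary outputs, and asked about more players. The best known bound for two players, due to Wang, is that $\delta^{-A}$ samples suffice for accuracy $\delta$, up to a constant factor. The exponent $A$ depends on the source, and exceeds $8$ even for binary outputs.

We show that the problem is decidable for every number of players, every finite source and all finite output alphabets, and that $\poly(1/\delta)$ samples suffice once these are fixed. The proof rests on a general fact: by identifying and fixing variables, any bounded vector-valued function on a finite product space can be reduced to boundedly many variables while its mean is almost unchanged. For two players we show that $O_\mu(D/\delta^2)$ samples suffice for every source, where $D$ is the number of joint outputs. The same holds for many players when the source has full support. We also show that polynomial dependence on $1/\delta$ is unavoidable in uniform bounds of this kind.
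\end{abstract}

\section{Introduction}

Suppose that $k$ players receive a long sequence of independent samples from a distribution $\mu$ on $\calA_1\times\dots\times\calA_k$, with player $t$ seeing only the $t$-th component of each sample. Each player then announces one symbol. Which joint laws can these symbols have, and how many samples are needed to come within distance $\delta$ of a law that is attainable in the limit?

This is the \emph{non-interactive simulation} problem. It grew out of the work of G\'acs and K\"orner \cite{GK73}, Wyner \cite{Wyn75} and Witsenhausen \cite{Wit75}. We use the formulation of Kamath and Anantharam \cite{KA16}, who also studied examples with three players. Since the number of samples is unlimited, exhaustive search cannot certify that a target is out of reach. It can do so once we have a computable bound on the number of samples that are worth using.

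\paragraph{Motivation.}
The multi-player model contains correlation distillation from noisy copies of a string \cite{MO05}. It also contains networks in which different groups of players share different sources, and sources built from linear secret sharing. These exhibit a phenomenon that the two-player methods cannot handle. Let $\mu$ be uniform on the triples of bits with even sum. Any two players are independent, yet the parities of the three strings satisfy an exact relation. A little noise destroys this relation when the strings are long. So we cannot begin by smoothing the strategies and passing to low-degree polynomials. Understanding which functions can correlate under a $k$-wise distribution is a substantial subject of its own (see, e.g., \cite{BKLM24}). We show that bounding the number of samples requires no such structure theory.

\paragraph{Bounding the Number of Samples: Previous Work and our Results.}
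Write $\alpha$ for the least non-zero probability of $\mu$, $\rho$ for its maximal correlation, and $D$ for the number of joint outputs. For two players with binary outputs, Ghazi, Kamath and Sudan \cite{GKS16} proved that
\[
\exp\Big(\poly\Big(\frac1\delta,\ \frac1{1-\rho},\ \log\frac1\alpha\Big)\Big)
\]
samples suffice, which gives a triply exponential algorithm. They asked for extensions to larger alphabets and to more players. De, Mossel and Neeman \cite{DMN18} obtained the first extension. Ghazi, Kamath and Raghavendra \cite{GKR18} then proved a bound of the above form, with $D$ as a further argument of the polynomial. For Gaussian sources, Heilman and Tarter \cite{HT22} gave a bound independent of $\delta$.

The closest work to ours is that of Wang \cite{Wan26}, who showed that $C_\mu(D/\delta)^{A_\mu}$ samples suffice for every finite two-player source. For binary outputs and $0<\rho<1$, Wang's exponent is any number above $2p(4p-3)/(p-2)^2$, where $p>2$ is a hypercontractive exponent of the source. This quantity always exceeds $8$, and it tends to infinity as $p\to2$.

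All of these results concern two players. To our knowledge, decidability has remained open for $k\ge3$. Our first result settles it (see Theorems~\ref{thm:general} and~\ref{thm:decide} for the formal statements).

\begin{theorem}[Informal]\label{thm:inf1}
For every number of players, every finite source and all finite output alphabets, $\poly(1/\delta)$ samples suffice to come $\delta$-close to any simulable law. Consequently, there is an algorithm that computes the distance from a given target to the set of simulable laws up to an additive $\delta$.
\end{theorem}

The degree of this polynomial depends on the alphabet sizes. Our second result replaces both it and Wang's exponent by $2$ in the two-player case (see Theorem~\ref{thm:quad}).

\begin{theorem}[Informal]\label{thm:inf2}
For every two-player source, $O(D/(\alpha^7\delta^2))$ samples suffice. For every $k$-player source with maximal correlation $\rho<1$, $O(k^6D/(\alpha^2(1-\rho)^2\delta^2))$ samples suffice. The implied constants are absolute.
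\end{theorem}

We add two impossibility results. First, any bound expressed in terms of $\alpha$, $1/(1-\rho)$, $D$ and $\delta$, as above, must grow at least like $\delta^{-1/2}$ (Proposition~\ref{prop:lower}). Second, the uniform distribution on $\{(0,0),(0,1),(1,0)\}$ cannot simulate two uniform bits with correlation $0.49$ (Proposition~\ref{prop:example}). This is the concrete instance left open in \cite{GKS16}.

\subsection{Proof Overview}

There are two ways of saving a sample that are available for every source. The players can \emph{fix} a sample to a constant in the support of $\mu$, or they can \emph{merge} several positions by reusing one sample in all of them.

Neither operation is enough alone. Take $n$ uniform signs, and record whether their sum is below $-\sqrt n$, above $\sqrt n$, or in between. If we fix all but $m<\sqrt n$ of the signs, one of the outcomes disappears. If we merge them into $m<\sqrt n$ groups, the probability of the middle outcome drops from about $0.68$ to at most $1/2$. Fixing shrinks the fluctuations of the sum, and merging inflates them.

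To prove Theorem~\ref{thm:inf1} we make these two effects cancel. Given a block of $r$ positions, we merge it with probability $1/r$. Otherwise we fix it to a random string whose letter frequencies almost exactly match $\mu$. Under this mixture, any two positions of the block are very nearly independent. If the positions also have almost the same first-order effect on the output law, then that law barely moves. The pigeonhole principle supplies such a block. When $n$ variables remain, both the drift and the variance per variable removed are $O(n^{-1-c})$ for some $c>0$. These errors are summable, so the total error does not depend on the initial number of samples.

For Theorem~\ref{thm:inf2} we merge all at once, by hashing the $n$ positions to $m$ samples. Given those samples, the hashed string is i.i.d.\ from their empirical distribution, which differs from $\mu$ by $O(1/\sqrt m)$. A function of many variables can detect this difference. However, each player can privately correct her own marginal, and we show that the remaining discrepancy is harmless when $\rho<1$. We then show that the output law is concentrated over the choice of the hash function, so that one hash function can be fixed in advance.

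Several ingredients come from earlier work. The strings used for fixing are Latin hypercube samples \cite{MBC79}, whose ability to cancel first-order terms is well known \cite{Ste87}. Eliminating variables by a random walk that nearly preserves a few statistics is in the spirit of discrepancy rounding \cite{LM15}. Hashing followed by correction of the marginals is a discrete counterpart of the normalized Gaussian projection of \cite{GKR18}, and our mean-and-variance analysis follows the plan of that paper. Hashing with random signs was recently used for low-degree quantum strategies by Dong et al.\ \cite{DJQYZ26}. A general source has no sign symmetry, which is why we need the correction.

\subsection{Roadmap of the paper}

Section~\ref{sec:prelim} contains the definitions and the formal theorems. Section~\ref{sec:overview} states the main technical lemma and derives decidability from it. Sections~\ref{sec:strat} and~\ref{sec:step} develop its ingredients, and Section~\ref{sec:together} completes its proof. Section~\ref{sec:quad} proves the quadratic bounds, and Section~\ref{sec:lower} proves the impossibility results. Section~\ref{sec:open} lists open questions.

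\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

\begin{itemize}
\item There are $k\ge2$ players. The source $\mu$ is a distribution on a finite set $\calA=\calA_1\times\dots\times\calA_k$. Letters of marginal probability zero are deleted.
\item $\Omega$ is the support of $\mu$, $s=|\Omega|$, and $\alpha=\min_{\omega\in\Omega}\mu(\omega)$. We exclude the trivial case $s=1$, so $2\le s\le1/\alpha$.
\item The output set is $\calU=\calU_1\times\dots\times\calU_k$, and $D=|\calU|$. We write $\calP(\calU)\subset\bbR^D$ for the set of distributions on $\calU$, and $\dTV$ for total variation distance.
\item Superscripts select players. Thus $x^t$ is player $t$'s part of $x\in\calA^n$, $x^{-t}$ is the rest of $x$, and $\mu^t$ is the $t$-th marginal of $\mu$.
\item $|v|$ is the Euclidean norm of a vector. For a function $F$ on a probability space, $\|F\|^2=\Ex|F|^2$ and $\|F\|_\infty=\max|F|$. For $F:\Omega^n\to\bbR^D$, we write $\overline F$ for its mean under $\mu^{\otimes n}$.
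\end{itemize}

\subsection{The non-interactive simulation problem}

\begin{defn}[Protocols and simulable laws]
For $n\ge1$, an \emph{$n$-sample protocol} is a tuple $f=(f_1,\dots,f_k)$ with $f_t:\calA_t^n\to\calP(\calU_t)$. Put
\[
F^f(x)=f_1(x^1)\otimes\dots\otimes f_k(x^k)\in\calP(\calU).
\]
The \emph{output law} of $f$ is the mean of $F^f$ under $\mu^{\otimes n}$. Let $\calS_n$ be the set of output laws of $n$-sample protocols. The set $\calS$ of \emph{simulable laws} is the closure of $\bigcup_n\calS_n$. Let $n^*(\delta)$ be the least $n$ such that every law in $\calS$ is within total variation distance $\delta$ of $\calS_n$.
\end{defn}

The sets $\calS_n$ are compact and increasing. To bound $n^*(\delta)$, it therefore suffices to approximate the laws in $\bigcup_n\calS_n$. Throughout, $0<\delta\le1$.

\begin{problem}[\GNIS, cf.\ \cite{GKS16}]
Fix a rational constant $C>1$. Given a source $\mu$, a target $\nu\in\calP(\calU)$ and $\delta$, all rational, distinguish the case $\dTV(\nu,\calS)\le\delta$ from the case $\dTV(\nu,\calS)\ge C\delta$.
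\end{problem}

Our main theorems are as follows. The quantity $\rho(\mu)$ is defined in Section~\ref{sec:es}.

\begin{theorem}[Arbitrary sources]\label{thm:general}
For every $k$, $\mu$ and $\calU$,
\[
n^*(\delta)\le\alpha^{-13}\Big(\frac{120\,s\,D^{3/2}}{\delta}\Big)^{13sD}.
\]
\end{theorem}

\begin{theorem}[Quadratic bounds]\label{thm:quad}\mbox{}
\begin{enumerate}
\item[(a)] For every $k$, if $\rho=\rho(\mu)<1$, then $n^*(\delta)\le\Big\lceil\dfrac{49\,k^6D}{\alpha^2(1-\rho)^2\delta^2}\Big\rceil$.
\item[(b)] For $k=2$ and every $\mu$, we have $n^*(\delta)=O\big(D/(\alpha^7\delta^2)\big)$, with an absolute implied constant.
\end{enumerate}
\end{theorem}

\begin{theorem}[Decidability of \GNIS]\label{thm:decide}
There is an algorithm that, given $k$ and rational $\mu$, $\nu$ and $\delta$, computes $\dTV(\nu,\calS)$ up to an additive $\delta$, and finds a protocol whose output law is within $\dTV(\nu,\calS)+\delta$ of $\nu$. In particular, \GNIS\ is decidable for every number of players.

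Up to a factor polynomial in the input length, the running time is $\exp\exp(\poly(1/\delta))$ for fixed $\mu$ and $\calU$, and is $\exp\exp(\poly(D,1/\alpha,1/\delta))$ for $k=2$.
\end{theorem}

\begin{remark}[Private coins]
As in \cite{GKR18,Wan26}, our protocols may use private coins. The definition in \cite{GKS16} is deterministic. The proof of Theorem~\ref{thm:general} maps deterministic protocols to deterministic ones, so it applies in both models.

Moreover, coins are cheap to remove if no marginal of $\mu$ is a point mass. Draw each player's answer to each possible input independently, once and for all. This preserves the output law in expectation. The joint answers on inputs $x$ and $y$ are independent unless $x^t=y^t$ for some $t$. Hence the variances of the $D$ output probabilities sum to at most $k(1-\alpha)^n$. Some deterministic protocol is therefore within $\frac12\sqrt{Dk(1-\alpha)^n}$ of the original one.
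\end{remark}

\subsection{The Efron--Stein decomposition and maximal correlation}\label{sec:es}

A real- or vector-valued function $F$ on a finite product probability space has a unique decomposition $F=\sum_{S\subseteq[n]}F_S$, where $F_S$ depends only on $x_S$ and has mean zero in each variable $x_i$ with $i\in S$. The components are orthogonal, so $\sum_S\|F_S\|^2=\|F\|^2$ (see \cite[Chapter 8]{OD14}). Every atom of $\Omega^S$ has probability at least $\alpha^{|S|}$, so on $(\Omega^n,\mu^{\otimes n})$ we have
\begin{equation}\label{eq:sup}
\|F_S\|_\infty^2\le\alpha^{-|S|}\|F_S\|^2 .
\end{equation}

The \emph{maximal correlation} $\rho(X;Y)$ is the maximum of $\Ex[g(X)g'(Y)]$ over real functions $g,g'$ of mean zero and variance one. It is $0$ if $X$ or $Y$ is constant. Equivalently, it is the norm of the operator $g\mapsto\Ex[g(X)\mid Y]$ on mean-zero functions. Following Mossel \cite{Mos10}, for a distribution $\pi$ on $\calA$ we put
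\[
\rho(\pi)=\max_t\ \rho(\omega^t;\omega^{-t}),\qquad\omega\sim\pi .
\]
For $k=2$ this is the usual notion. If $\pi$ has full support, then $\rho(\pi)<1$.

\begin{fact}[cf.\ \cite{Mos10}]\label{fact:tensor}
Let $(X_1,Y_1),\dots,(X_n,Y_n)$ be independent pairs, each with maximal correlation at most $\kappa$. For every real function $g$ of $X$, the $S$-component of $\Ex[g(X)\mid Y]$ is $\Ex[g_S(X)\mid Y]$, and its norm is at most $\kappa^{|S|}\|g_S\|$.
\end{fact}

Indeed, the conditional expectation is a tensor product of $n$ operators. Each of them fixes constants, and maps mean-zero functions to mean-zero functions with operator norm at most $\kappa$.

\section{Main Technical Lemma and Overview}\label{sec:overview}

\begin{defn}[Minor]
A \emph{minor of arity $m$} of $F:\Omega^n\to\bbR^D$ is a function $F':\Omega^m\to\bbR^D$ of the form $F'(z)=F(x_1(z),\dots,x_n(z))$, where each $x_i(z)$ is either a constant in $\Omega$ or one of the variables $z_1,\dots,z_m$.
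\end{defn}

A variable may be used many times or not at all. A minor of a minor is a minor, and $\|F'\|_\infty\le\|F\|_\infty$. The main technical lemma makes no reference to players.

\begin{theorem}\label{thm:minor}
Let $q=sD$ and $0<\eps\le2$. For every $n$, every $F:\Omega^n\to\bbR^D$ with $\|F\|_\infty\le1$ has a minor $F'$ of arity at most
\[
n_0=\alpha^{-13}(240\,q/\eps)^{13q}
\]
such that $|\overline{F'}-\overline F|\le\eps$.
\end{theorem}

\subsection{Proof overview}

\begin{description}
\item[Step 1:] \emph{Stratified restrictions.} We construct a random string in $\Omega^r$ whose letter counts are almost constant. Its entries are slightly negatively correlated, and mixing it with the all-equal string removes nearly all of this correlation (Section~\ref{sec:strat}).
\item[Step 2:] \emph{Merging or fixing a block.} We find many variables whose first-order components almost agree, and apply this mixture to a random block of them. The random choice of the block makes the higher-order components inside it small (Section~\ref{sec:step}).
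\item[Step 3:] \emph{Iteration.} We repeat Step 2 until at most $n_0$ variables remain. The means form a martingale plus a summable drift (Section~\ref{sec:together}).
\end{description}

\subsection{Decidability of Gap-Non-Int-Sim}

\begin{proof}[Proof of Theorem~\ref{thm:general}, assuming Theorem~\ref{thm:minor}]
Let $f$ be a protocol. The values of $F^f$ are probability vectors, so $\|F^f\|_\infty\le1$. Apply Theorem~\ref{thm:minor} to $F^f$ on $\Omega^n$ with $\eps=2\delta/\sqrt D$, and let $z\mapsto x(z)$ be the resulting substitution.

Each entry of $x(z)^t$ is a constant or an entry of $z^t$. Hence $f'_t(z^t)=f_t(x(z)^t)$ defines a protocol $f'$ with at most $n_0$ samples, and $F^{f'}$ is the minor in question. By Cauchy--Schwarz, the two output laws are within total variation distance $\sqrt D\,\eps/2=\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decide}, assuming Theorems~\ref{thm:general} and~\ref{thm:quad}]
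Compute an integer $n\ge n^*(\delta/2)$ from Theorem~\ref{thm:general}, or from Theorem~\ref{thm:quad}(b) if $k=2$. Put $M=\lceil kD/\delta\rceil$. Enumerate the $n$-sample protocols in which all probabilities are multiples of $1/M$. Return one whose output law is closest to $\nu$, together with its distance from $\nu$.

This distance is at least $\dTV(\nu,\calS)$. Conversely, some $n$-sample protocol achieves distance at most $\dTV(\nu,\calS)+\delta/2$. Rounding its values to the grid changes each $f_t(x^t)$ by at most $|\calU_t|/(2M)$ in total variation, and so changes the output law by at most $kD/(2M)\le\delta/2$. There are at most $(M+1)^{kDs^n}$ candidates, which gives the running times. To decide \GNIS, use any accuracy smaller than $(C-1)\delta$.
\end{proof}

\section{Stratified Restrictions}\label{sec:strat}

\begin{lem}[Stratified strings]\label{lem:strat}
For every $r\ge2$ there is a random string $a\in\Omega^r$ with the following properties. All functions below take values in $\bbR^D$, and means and norms refer to $\mu$ or $\mu\otimes\mu$.
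\begin{enumerate}
\item[(i)] Each $a_i$ has law $\mu$.
\item[(ii)] If $i\ne j$ and $g$ is a mean-zero function on $\Omega^2$, then
\[
\Big|\Big(1-\frac1r\Big)\Ex g(a_i,a_j)+\frac1r\Ex_{\omega\sim\mu}g(\omega,\omega)\Big|\le\frac{2s}{r^2}\|g\|_\infty .
\]
\item[(iii)] If $\phi$ has mean zero, then $\Ex|\sum_i\phi(a_i)|^2\le s\|\phi\|_\infty^2$.
\item[(iv)] If $\psi_1,\dots,\psi_r$ have mean zero, then $\Ex|\sum_i\psi_i(a_i)|^2\le2r\max_i\|\psi_i\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Partition $[0,1)$ into $s$ intervals, one of length $\mu(\omega)$ labelled by each $\omega\in\Omega$. For $\ell\in[r]$, let $\beta_\ell$ be the law of the label of a uniform point of $[(\ell-1)/r,\ell/r)$. Then $\sum_\ell\beta_\ell=r\mu$, and all but at most $s-1$ of the $\beta_\ell$ are point masses. Draw $y_\ell\sim\beta_\ell$ independently, and let $a$ list $y_1,\dots,y_r$ in a uniformly random order.

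Item (i) is immediate. For $i\ne j$, the law of $(a_i,a_j)$ is
\begin{equation}\label{eq:pair}
\frac1{r(r-1)}\sum_{\ell\ne\ell'}\beta_\ell\otimes\beta_{\ell'}
=\frac1{r(r-1)}\Big(r^2\mu\otimes\mu-\sum_\ell\beta_\ell\otimes\beta_\ell\Big).
\end{equation}
Hence the vector in (ii) equals
\[
\frac1{r^2}\sum_\ell\Big(\Ex_{\omega\sim\beta_\ell}g(\omega,\omega)-\Ex_{\beta_\ell\otimes\beta_\ell}g\Big).
\]
A summand vanishes when $\beta_\ell$ is a point mass, and has norm at most $2\|g\|_\infty$ otherwise. This proves (ii).

The sum in (iii) equals $\sum_\ell\phi(y_\ell)$. It has mean zero, its terms are independent, and fewer than $s$ of them are non-constant. This proves (iii).

For (iv), Jensen's inequality gives $\sum_\ell|\Ex_{\beta_\ell}\psi_i|^2\le r\|\psi_i\|^2$. By \eqref{eq:pair} and Cauchy--Schwarz,
\[
|\Ex\langle\psi_i(a_i),\psi_j(a_j)\rangle|\le\frac{\|\psi_i\|\,\|\psi_j\|}{r-1}\qquad(i\ne j).
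\]
Now add the $r$ diagonal terms and the $r(r-1)$ off-diagonal terms.
\end{proof}

\section{Merging or Fixing a Block}\label{sec:step}

Recall that $q=sD\ge2$. For real $x>0$, define
\[
\eta(x)=3\,(\alpha^{13}x)^{-1/(13q)} .
\]

\begin{lem}[One step]\label{lem:step}
Let $n$ satisfy $\eta=\eta(n)\le1$, and put $r=\lceil n^{2/13}\rceil$. Then $2\le r\le n/2$. Moreover, every $F:\Omega^n\to\bbR^D$ with $\|F\|_\infty\le1$ has a random minor $F'$ of arity $n-r+1$ for which $\Delta=\overline{F'}-\overline F$ satisfies
\[
|\Ex\Delta|\le2\eta\,\frac rn\qquad\text{and}\qquad\Ex|\Delta|^2\le13\eta^2\,\frac rn .
\]
\end{lem}

\begin{proof}
Put $\Lambda=n^{1/13}$ and $K=\alpha\Lambda$. The definitions give
\begin{equation}\label{eq:params}
K=(3/\eta)^q\ge9/\eta^2,\qquad\Lambda\ge2K\ge18,\qquad s\le1/\alpha=\Lambda/K,\qquad\Lambda^2\le r\le1.01\Lambda^2 .
\end{equation}
In particular, $2\le r\le n/2$.

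\medskip\noindent\emph{Finding similar variables.}
Since $\sum_i\|F_{\{i\}}\|^2\le1$, at least $n/2$ indices $i$ satisfy $\|F_{\{i\}}\|\le\sqrt{2/n}$. These functions lie in a ball of radius $\sqrt{2/n}$ in the $q$-dimensional Euclidean space $L^2(\Omega,\mu;\bbR^D)$. Take a maximal subfamily whose pairwise distances exceed $\eta\sqrt{2/n}$. By comparing volumes, it has at most $(1+2/\eta)^q\le K$ members. Hence there are a member $\phi$ and a set $C\subseteq[n]$ of size $N\ge n/(2K)$ such that
\begin{equation}\label{eq:cell}
\|\phi\|^2\le2/n\qquad\text{and}\qquad\|\psi_i\|^2\le2\eta^2/n\quad(i\in C),\qquad\text{where }\psi_i=F_{\{i\}}-\phi .
\end{equation}
The functions $\phi$ and $\psi_i$ have mean zero. Put $\theta=r/\sqrt{\alpha N}$. Since $\alpha N\ge n/(2\Lambda)$, we have
\begin{equation}\label{eq:theta}
\theta^2\le2\Lambda r^2/n\le3\Lambda^{-8}.
\end{equation}
Thus $\theta\le1/2$, and in particular $r\le N$.

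\medskip\noindent\emph{The random minor.}
Choose a uniformly random $r$-element set $B\subseteq C$. Independently of $B$, do one of the following.
\begin{itemize}
\item \emph{Merge}, with probability $1/r$: replace all variables in $B$ by one new variable.
\item \emph{Fix}, with probability $1-1/r$: set the variables in $B$ to the string $a$ of Lemma~\ref{lem:strat}, which we now index by $B$. Add one unused variable.
\end{itemize}
In both cases the arity is $n-r+1$. If $S\not\subseteq B$, then $F_S$ still has mean zero in an untouched variable. Therefore $\Delta=\sum_{d\ge1}\Delta_d$, where
\[
\Delta_d=\sum_{S\subseteq B,\ |S|=d}
\begin{cases}
\Ex_{\omega\sim\mu}F_S(\omega,\dots,\omega)&\text{if we merge,}\\
F_S(a_S)&\text{if we fix.}
\end{cases}
\]
Let $R_d=\sum_{S\subseteq B,\,|S|=d}\|F_S\|_\infty$, so that $|\Delta_d|\le R_d$. This sum has at most $r^d$ terms, and any given $d$-element set lies in $B$ with probability at most $(r/N)^d$. By Cauchy--Schwarz and \eqref{eq:sup},
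\begin{equation}\label{eq:Rd}
\Ex R_d^2\le r^d\alpha^{-d}(r/N)^d\sum_{|S|=d}\|F_S\|^2\le\theta^{2d}.
\end{equation}

\medskip\noindent\emph{The mean.}
By Lemma~\ref{lem:strat}(i), $\Ex\Delta_1=0$. Applying Lemma~\ref{lem:strat}(ii) conditionally on $B$ gives
\[
|\Ex\Delta_2|\le\frac{2s}{r^2}\Ex R_2\le\frac{2s\theta^2}{r^2}\le\frac{4s\Lambda}n\le\frac{4\Lambda^2}{Kn}.
\]
By \eqref{eq:Rd} and \eqref{eq:theta},
\[
\sum_{d\ge3}|\Ex\Delta_d|\le2\theta^3\le11\Lambda^{-12}=\frac{11\Lambda}n\le\frac{11\Lambda^2}{Kn}.
\]
Using \eqref{eq:params}, we conclude that $|\Ex\Delta|\le15r/(Kn)\le2\eta r/n$.

\medskip\noindent\emph{The second moment.}
If we merge, then $\Delta_1=0$. If we fix, then
\[
\Delta_1=\sum_{i\in B}\phi(a_i)+\sum_{i\in B}\psi_i(a_i).
\]
By Lemma~\ref{lem:strat}(iii) and (iv), together with \eqref{eq:sup} and \eqref{eq:cell}, these two sums have second moments at most $2s/(\alpha n)$ and $4\eta^2r/n$. By \eqref{eq:Rd} and Minkowski's inequality, $\sum_{d\ge2}\Delta_d$ has second moment at most $(2\theta^2)^2$. Hence
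\[
\Ex|\Delta|^2\le\frac{6s}{\alpha n}+\frac{12\eta^2r}n+12\theta^4 .
\]
Here $s/\alpha\le\Lambda^2/K^2\le r/K^2$, and $12\theta^4\le108\Lambda^{-3}/n\le1/n\le r/(K^2n)$. So
\[
\Ex|\Delta|^2\le\Big(12\eta^2+\frac7{K^2}\Big)\frac rn\le13\eta^2\,\frac rn.\qedhere
\]
\end{proof}

\section{Putting the Steps Together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
Put $\eta_0=\eta(n_0)=\eps/(80q)\le1$. We may assume that $n>n_0$. Apply Lemma~\ref{lem:step} to the current minor, with fresh randomness, for as long as its arity exceeds $n_0$. The arities $n=m_1>m_2>\dots>m_{L+1}$ do not depend on the random choices, and $n_0/2\le m_{L+1}\le n_0$.

Let $r_i$ be the block size in step $i$. Then $r_i\le2(r_i-1)=2(m_i-m_{i+1})$. Since $\eta(x)/x$ is decreasing,
\begin{equation}\label{eq:sum}
\sum_{i=1}^L\eta(m_i)\frac{r_i}{m_i}\le2\int_{n_0/2}^\infty\frac{\eta(x)}x\,dx=26q\cdot2^{1/(13q)}\eta_0\le27q\eta_0 .
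\end{equation}

Let $Z_i$ be the change of the mean in step $i$, and let $b_i$ be its conditional expectation given the earlier steps. By Lemma~\ref{lem:step} and \eqref{eq:sum}, we always have $\sum_i|b_i|\le54q\eta_0$. The vectors $Z_i-b_i$ are martingale differences, and $\eta(m_i)\le\eta_0$ for $i\le L$. Hence
\[
\Ex\Big|\sum_i(Z_i-b_i)\Big|^2\le\sum_i\Ex|Z_i|^2\le13\eta_0\cdot27q\eta_0\le(19q\eta_0)^2 .
\]
The final minor $F'$ therefore satisfies $\Ex|\overline{F'}-\overline F|\le73q\eta_0\le\eps$. Some outcome of the random choices gives the required minor.
\end{proof}

\section{Quadratic Bounds by Hashing}\label{sec:quad}

This section proves Theorem~\ref{thm:quad}. It does not use Theorem~\ref{thm:minor}. To cover two-player sources with $\rho=1$, we allow different positions to be drawn from different sources.

\begin{lem}[Compression by hashing]\label{lem:compress}
Let $\mu_1,\dots,\mu_b$ be distributions on $\calA$ with $\rho(\mu_i)\le\rho<1$. Suppose that their non-zero probabilities are at least $\alpha$, and that their support sizes sum to at most $1/\alpha$. Let $c:[n]\to[b]$, let $f$ be an $n$-sample protocol, and let $\nu$ be the mean of $F^f$ under $\bigotimes_j\mu_{c(j)}$.

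Then for every $m\ge2$ there is a protocol that uses $m$ independent samples of each $\mu_i$, and whose output law is within total variation distance
\[
\frac{7k^3\sqrt D}{\alpha(1-\rho)\sqrt m}
\]
of $\nu$.
\end{lem}

The proof needs two lemmas. The first controls the bias of the construction, and the second controls its variance.

\subsection{Perturbations that preserve the marginals}

\begin{lem}\label{lem:stable}
Let $\lambda\ge0$. For $j\in[n]$, let $\pi_j$ and $\pi'_j$ be distributions on $\calA$ with the same $k$ marginals, such that $\rho(\pi_j)\le\rho<1$ and $\pi'_j\ge(1-\lambda)\pi_j$ pointwise. Then for every $n$-sample protocol $f$, the means of $F^f$ under $\bigotimes_j\pi_j$ and under $\bigotimes_j\pi'_j$ are within total variation distance $4k^2\sqrt D\,\lambda/(1-\rho)$.
\end{lem}

\begin{proof}
We may assume that $\lambda\le1/2$, since otherwise the bound exceeds $1$. For any real function $g$ of $\omega^t$,
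\[
\min_{g'}\Ex_{\pi_j}\big(g(\omega^t)-g'(\omega^{-t})\big)^2=\Var g-\Var\Ex_{\pi_j}[g\mid\omega^{-t}]\ge(1-\rho^2)\Var g .
\]
Under $\pi'_j$ the minimum is at least half as large, and $\Var g$ is unchanged. So both $\rho(\pi_j)$ and $\rho(\pi'_j)$ are at most $\kappa=\sqrt{(1+\rho^2)/2}$. Note that $1-\kappa\ge(1-\rho)/4$.

Put $\sigma_j=\pi'_j-\pi_j$. This is the difference of the non-negative measures $\pi'_j-(1-\lambda)\pi_j$ and $\lambda\pi_j$, each of which has $t$-th marginal $\lambda\pi_j^t$. Thus
\begin{equation}\label{eq:sigma}
\sigma_j^t=0\qquad\text{and}\qquad|\sigma_j|^t\le2\lambda\pi_j^t\qquad\text{for every player }t,
\end{equation}
where $|\sigma_j|^t$ denotes the $t$-th marginal of the measure $a\mapsto|\sigma_j(a)|$.

\medskip\noindent\emph{A hybrid argument.}
Fix an event $W\subseteq\calU$, and define the multilinear form $\tau(v_1,\dots,v_k)=\sum_{u\in W}\prod_tv_t(u_t)$. The two probabilities of $W$ differ by
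\begin{equation}\label{eq:hybrid}
\sum_{j=1}^n\ \sum_{a\in\calA}\sigma_j(a)\Ex_{x_{-j}}\tau\big(f_1(x^1),\dots,f_k(x^k)\big).
\end{equation}
Here $x_j=a$, and the other positions are independent, with $x_i\sim\pi'_i$ for $i<j$ and $x_i\sim\pi_i$ for $i>j$. We take norms and Efron--Stein components of player $t$'s functions with respect to the marginals $\pi_i^t$, which are the same in all hybrids.

Fix $j$. Let $e_t$ be the average of $f_t$ over position $j$, and let $d_t=f_t-e_t$. Expand by multilinearity, and group the terms according to their first two factors of type $d$:
\begin{align*}
\tau(f_1,\dots,f_k)={}&\tau(e_1,\dots,e_k)+\sum_t\tau(e_1,\dots,e_{t-1},d_t,e_{t+1},\dots,e_k)\\
&+\sum_{t<t'}\tau(e_1,\dots,e_{t-1},d_t,e_{t+1},\dots,e_{t'-1},d_{t'},f_{t'+1},\dots,f_k).
\end{align*}
Each term on the first line depends on at most one component of $a$. By \eqref{eq:sigma}, these terms contribute nothing to \eqref{eq:hybrid}. The term indexed by $(t,t')$ equals
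\[
\sum_{u\in\calU_t,\ u'\in\calU_{t'}}d_{t,u}\,d_{t',u'}\,R_{u,u'} .
\]
Here $d_{t,u}$ is the $u$-th entry of $d_t$. The function $R_{u,u'}$ takes values in $[0,1]$ and depends only on the inputs of the players other than $t$ and $t'$.

\medskip\noindent\emph{Bounding one term.}
Fix $a,t,t',u,u'$ as well. For functions $g$ of $x^t_{-j}$ and $g'$ of $x^{t'}_{-j}$, define an operator $M$ by $\langle g,Mg'\rangle=\Ex[g\,g'R_{u,u'}]$. Let $T$ and $T'$ be the positive definite operators on the two function spaces that multiply each $S$-component by $\kappa^{|S|}$.

The product $g'R_{u,u'}$ is a function of $x^{-t}_{-j}$ with norm at most $\|g'\|$. By Fact~\ref{fact:tensor},
\[
|\langle g,Mg'\rangle|\le\big\|\Ex[g\mid x^{-t}_{-j}]\big\|\,\|g'\|\le\|Tg\|\,\|g'\| .
\]
So $T^{-1}M$ has operator norm at most $1$. By symmetry, so does $MT'^{-1}$.

We interpolate between these two bounds by the standard argument for Heinz's inequality. Put $X=T^{-1/2}MT'^{-1/2}$. Then $T^{1/2}XX^*T^{-1/2}=(MT'^{-1})(T^{-1}M)^*$, so the eigenvalues of $XX^*$ are at most $1$. Thus $X$ has norm at most $1$, that is,
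\begin{equation}\label{eq:heinz}
|\Ex[g\,g'R_{u,u'}]|\le\|T^{1/2}g\|\,\|T'^{1/2}g'\| .
\end{equation}

\medskip\noindent\emph{Summing the terms.}
We apply \eqref{eq:heinz} to $d_{t,u}$ and $d_{t',u'}$, with position $j$ set to $a^t$ and $a^{t'}$ respectively. Define
\[
I_j(t,u)=\Ex_{a^t\sim\pi_j^t}\|T^{1/2}d_{t,u}(\,\cdot\,,a^t)\|^2=\sum_{S\ni j}\kappa^{|S|-1}\|(f_{t,u})_S\|^2 .
\]
Since $\ell\kappa^{\ell-1}\le1/(1-\kappa)$ for every integer $\ell\ge1$, we have $\sum_jI_j(t,u)\le\|f_{t,u}\|^2/(1-\kappa)$. Apply Cauchy--Schwarz over $a$, using \eqref{eq:sigma}, and then over $j$. This bounds the absolute value of \eqref{eq:hybrid} by
\[
\sum_{t<t'}\sum_{u,u'}\sum_j2\lambda\sqrt{I_j(t,u)I_j(t',u')}\le\frac{2\lambda}{1-\kappa}\sum_{t<t'}\sum_{u,u'}\|f_{t,u}\|\,\|f_{t',u'}\| .
\]
Finally, $\sum_u\|f_{t,u}\|^2\le1$, so $\sum_u\|f_{t,u}\|\le\sqrt{|\calU_t|}$. The right side is therefore at most $k^2\sqrt D\,\lambda/(1-\kappa)\le4k^2\sqrt D\,\lambda/(1-\rho)$.
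\end{proof}

\subsection{Concentration over the hash function}

The \emph{type} of a string is its empirical distribution. Fix $c:[n]\to[b]$. For an array $z=(z_{i,\ell})_{i\in[b],\,\ell\in[m]}$ and a map $h:[n]\to[m]$, write $z\circ h$ for the string $(z_{c(j),h(j)})_{j\in[n]}$.

\begin{lem}\label{lem:hash}
Let $p_1,\dots,p_b$ be types of strings of length $m\ge2$, whose support sizes sum to at most $1/\alpha$. Let the rows of $z$ be independent, with row $i$ uniform among the strings of type $p_i$. Let $H$ be a $\calP(\calU)$-valued function on the support of $\bigotimes_jp_{c(j)}$, and let $\zeta$ be its mean under this measure. Then, for a uniformly random $h$,
\[
\Ex_h\dTV\Big(\Ex_zH(z\circ h),\ \zeta\Big)\le\frac1\alpha\sqrt{\frac D{2m}} .
\]
\end{lem}

\begin{proof}
Fix $u\in\calU$ and decompose the entry $H_u$ with respect to $\bigotimes_jp_{c(j)}$. Let $J$ be the sum of its components with $|S|\ge2$. Then $\|J\|^2\le\|H_u\|^2\le\zeta_u$.

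For fixed $h$ and random $z$, the $j$-th entry of $z\circ h$ has law $p_{c(j)}$. The first-order components therefore average to zero, and $\Ex_zH_u(z\circ h)-\zeta_u=\Ex_zJ(z\circ h)$. If $z'$ is an independent copy of $z$, then
\begin{equation}\label{eq:var}
\Ex_h\Big(\Ex_zH_u(z\circ h)-\zeta_u\Big)^2=\Ex_{z,z'}\Ex_hJ(z\circ h)J(z'\circ h).
\end{equation}

Now fix $z$ and $z'$. Let $\kappa_i$ be the maximal correlation of the pair $(z_{i,\ell},z'_{i,\ell})$ for a uniform $\ell\in[m]$, and put $\kappa=\max_i\kappa_i\le1$. Over random $h$, the $n$ pairs $((z\circ h)_j,(z'\circ h)_j)$ are independent, and both marginals of the $j$-th pair equal $p_{c(j)}$. By Fact~\ref{fact:tensor}, the inner expectation in \eqref{eq:var} is at most $\kappa^2\|J\|^2$.

It remains to bound $\Ex\kappa^2$. Let $\chi$ and $\chi'$ range over an orthonormal basis of the mean-zero functions in $L^2(p_i)$. Bounding the operator norm by the Frobenius norm gives
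\[
\kappa_i^2\le\sum_{\chi,\chi'}\Big(\frac1m\sum_\ell\chi(z_{i,\ell})\chi'(z'_{i,\ell})\Big)^2 .
\]
We have $\Ex\chi(z_{i,\ell})^2=1$, and $\sum_\ell\chi(z_{i,\ell})$ is always zero. By exchangeability, $\Ex\chi(z_{i,\ell})\chi(z_{i,\ell'})=-1/(m-1)$ for $\ell\ne\ell'$. Each square above therefore has expectation
\[
\frac1{m^2}\Big(m+\frac{m(m-1)}{(m-1)^2}\Big)=\frac1{m-1}.
\]
Over all $i$ there are at most $1/\alpha^2$ squares, so $\Ex\kappa^2\le2/(\alpha^2m)$. The expected total variation distance is thus at most $\frac12\sum_u\sqrt{2\zeta_u/(\alpha^2m)}$. Since $\sum_u\sqrt{\zeta_u}\le\sqrt D$, the lemma follows.
\end{proof}

\subsection{The compressed protocol}

\begin{proof}[Proof of Lemma~\ref{lem:compress}]
Let row $i$ of $z$ consist of the $m$ samples of $\mu_i$, and let $p_i$ be its type. Player $t$ knows the marginal $p_i^t$. She defines a \emph{correction channel} for row $i$ as follows. On an input letter $a$ with $p_i^t(a)>0$, it outputs $a$ with probability $\min\{1,\mu_i^t(a)/p_i^t(a)\}$. Otherwise it outputs a letter drawn with probabilities proportional to $\max\{\mu_i^t-p_i^t,0\}$. This channel maps $p_i^t$ to $\mu_i^t$ exactly.

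For each $h:[n]\to[m]$, define a protocol as follows. For every $j\in[n]$, player $t$ passes $(z\circ h)_j^t$ through her channel for row $c(j)$, using fresh private coins. She then applies $f_t$ to the resulting string. Let $\nu_h$ be the output law of this protocol.

Condition on $p=(p_1,\dots,p_b)$. Then $z$ is distributed as in Lemma~\ref{lem:hash}, and all the channels are determined. Hence the output law given $z$ has the form $H_p(z\circ h)$, for a function $H_p$ that does not depend on $h$. Let $\zeta_p$ be the mean of $H_p$ under $\bigotimes_jp_{c(j)}$. This is also the mean of $F^f$ under $\bigotimes_j\mu'_{c(j)}$, where $\mu'_i$ is the image of $p_i$ under the $k$ channels for row $i$.

The distribution $\mu'_i$ has the same marginals as $\mu_i$. Let $\xi$ be the maximum of $|p_i(\omega)/\mu_i(\omega)-1|$ over all $i$ and all $\omega$ in the support of $\mu_i$. Each channel keeps its input with probability at least $1/(1+\xi)\ge1-\xi$. So if $\xi\le1$, then
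\[
\mu'_i\ge(1-\xi)^kp_i\ge(1-\xi)^{k+1}\mu_i\ge(1-(k+1)\xi)\mu_i .
\]
The resulting inequality is trivial if $\xi>1$. Lemma~\ref{lem:stable} now gives
\[
\dTV(\zeta_p,\nu)\le4k^2(k+1)\sqrt D\,\xi/(1-\rho).
\]
Also $\Ex\xi^2\le\sum_{i,\omega}1/(m\mu_i(\omega))\le1/(\alpha^2m)$. Combining this with Lemma~\ref{lem:hash} and averaging over $p$, we get
\[
\Ex_h\dTV(\nu_h,\nu)\le\frac1\alpha\sqrt{\frac D{2m}}+\frac{4k^2(k+1)\sqrt D}{\alpha(1-\rho)\sqrt m}\le\frac{7k^3\sqrt D}{\alpha(1-\rho)\sqrt m}.
\]
Some fixed $h$ attains this bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
Part (a) is the case $b=1$ of Lemma~\ref{lem:compress}.

For part (b), view $\Omega$ as the edge set of a bipartite graph on $\calA_1\sqcup\calA_2$. Let $\mu_1,\dots,\mu_b$ be the conditional laws of $\mu$ on its connected components. Both players can tell which component contains a given sample.

We claim that $\rho(\mu_i)\le1-2\alpha^2$. This is clear if a marginal of $\mu_i$ is a point mass. Otherwise let $g,g'$ attain the maximal correlation. Since $\Var g=1$, two values of $g$ differ by at least $2$. Join the corresponding vertices by a path with at most $s$ edges. Cauchy--Schwarz along this path gives
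\[
2(1-\rho(\mu_i))=\Ex_{\mu_i}\big(g(\omega^1)-g'(\omega^2)\big)^2\ge4\alpha/s\ge4\alpha^2 ,
\]
as claimed. If $b=1$, we are done by part (a).

Suppose that $b\ge2$, and let $\nu$ be the output law of an $n$-sample protocol. Conditioning on the components of the samples expresses $\nu$ as a mixture of laws of the form treated in Lemma~\ref{lem:compress}. By Carath\'eodory's theorem, $\nu=\sum_{\ell=1}^Dw_\ell\nu_\ell$ for some $D$ such laws and some probability vector $w$. Put $m=\lceil84^2D/(\alpha^6\delta^2)\rceil$. By Lemma~\ref{lem:compress}, each $\nu_\ell$ can be produced to within $\delta/3$ from $m$ samples of every $\mu_i$. The players proceed as follows.
\begin{enumerate}
\item They read the components of $L=\lceil\alpha^{-1}\ln(3D/\delta)\rceil$ samples. This gives a common random string whose atoms have probability at most $(1-\alpha)^L\le\delta/(3D)$. By grouping consecutive atoms, they choose a common index $\ell$ whose probabilities are each within $\delta/(3D)$ of those of $w$.
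\item They draw $\lceil2m/\alpha\rceil$ further samples and keep the first $m$ in each component. Each component receives at least $2m$ samples in expectation. By Chebyshev's inequality and a union bound, some component falls short with probability at most $2/(\alpha m)\le\delta/3$. In that case they answer arbitrarily.
\item Otherwise they run the protocol for $\nu_\ell$. Given all the component labels, the retained samples are independent and have the required laws.
\end{enumerate}
The total error is at most $\delta$, and the number of samples is $O(D/(\alpha^7\delta^2))$.
\end{proof}

\section{Two Impossibility Results}\label{sec:lower}

In this section there are two players, with inputs $x,y$ and outputs in $\{\pm1\}$. We describe a protocol by the conditional means $f(x),g(y)\in[-1,1]$ of the outputs. We write $\DSBS(\gamma)$ for the law of two uniform signs with correlation $\gamma$. If the output law is within $\delta$ of $\DSBS(\gamma)$, then
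\begin{equation}\label{eq:cov}
\Ex[fg]-\Ex[f]\Ex[g]\ge\gamma-2\delta-4\delta^2 .
\end{equation}

\subsection{Polynomially many samples are necessary}

\begin{proposition}\label{prop:lower}
For every $\delta\le1/64$ there is a $3\times3$ source with $\alpha\ge1/128$ and $\rho\le1/8$ for which, with binary outputs, $n^*(\delta)\ge1/(1600\sqrt\delta)$.
\end{proposition}

\begin{proof}
Let $\beta$ give probabilities $\frac18,\frac34,\frac18$ to the values $-2,0,2$. It has mean zero and variance one. Put $\gamma=\sqrt\delta$ and
\[
\mu(x,y)=\beta(x)\beta(y)(1+\gamma xy).
\]
Then $\alpha\ge1/128$ and $\rho(\mu)=\gamma$. As in \cite{Wit75}, the central limit theorem shows that the signs of $\sum_ix_i$ and $\sum_iy_i$ converge in law to $\nu=\DSBS(\frac2\pi\arcsin\gamma)$. So $\nu$ is simulable.

We first show that every unit vector $a\in\bbR^n$ satisfies
\begin{equation}\label{eq:khin}
\Ex\Big|\sum_ia_ix_i\Big|\le\sqrt{2/\pi}-\frac1{300n}.
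\end{equation}
We use characteristic functions, as in Haagerup's work on the Khintchine inequality \cite{Haa81}. The characteristic function of $\beta$ is $\psi(t)=(3+\cos2t)/4>0$. The function $v(t)=\ln\psi(t)+t^2/2$ satisfies $v(0)=v'(0)=0$ and
\[
v''(t)=\frac{(1-\cos2t)(5-\cos2t)}{(3+\cos2t)^2}\ge\frac{\sin^2t}2 .
\]
So $v\ge0$ everywhere. For $|t|\le1$ we have $\sin^2t\ge2t^2/3$, and hence $v(t)\ge t^4/36$. Apply the identity $|w|=\frac2\pi\int_0^\infty(1-\cos tw)\,t^{-2}\,dt$ to $\sum_ia_ix_i$ and to a standard Gaussian. Since $\sum_ia_i^4\ge1/n$, we obtain
\[
\sqrt{2/\pi}-\Ex\Big|\sum_ia_ix_i\Big|
=\frac2\pi\int_0^\infty e^{-t^2/2}\,\frac{e^{\sum_iv(a_it)}-1}{t^2}\,dt
\ge\frac{2e^{-1/2}}\pi\int_0^1\frac{t^2}{36n}\,dt\ge\frac1{300n}.
\]

Now take an $n$-sample protocol, and put $\widehat f(S)=\Ex[f(x)\prod_{i\in S}x_i]$, and likewise for $g$. For a unit vector $a$ we have $\sum_ia_i\widehat f(\{i\})\le\Ex|\sum_ia_ix_i|$. So \eqref{eq:khin} gives $\sum_i\widehat f(\{i\})^2\le2/\pi-1/(400n)$, and the same holds for $g$. Expanding the density $\prod_i(1+\gamma x_iy_i)$, and using Cauchy--Schwarz and Bessel's inequality, we get
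\[
\Ex[fg]-\Ex[f]\Ex[g]=\sum_{S\ne\emptyset}\gamma^{|S|}\widehat f(S)\widehat g(S)\le\gamma\Big(\frac2\pi-\frac1{400n}\Big)+\gamma^2 .
\]
If the output law is within $\delta$ of $\nu$, then \eqref{eq:cov} and $\arcsin\gamma\ge\gamma$ give $\gamma/(400n)\le3\delta+4\delta^2\le4\delta$. This is the stated bound on $n$.
\end{proof}

\subsection{The example of Ghazi, Kamath and Sudan}

The following argument uses the not-all-equal inequality familiar from Kalai's Fourier-analytic treatment of Arrow's theorem \cite{Kal02}.

\begin{proposition}\label{prop:example}
Let $\mu$ be uniform on $\{(0,0),(0,1),(1,0)\}$. Every protocol satisfies $\Ex[fg]-\Ex[f]\Ex[g]\le4/9$. In particular, no output law is within $0.02$ of $\DSBS(0.49)$.
\end{proposition}

\begin{proof}
The function $\phi(x)=(3x-1)/\sqrt2$ has mean zero and variance one, and $\Ex\phi(x)\phi(y)=-1/2$. Expanding in the orthonormal basis of products of $\phi$ gives $\Ex[f(x)g(y)]=\sum_S(-1/2)^{|S|}\widehat f(S)\widehat g(S)$. Let $W_{\rm odd}$ and $W_{\rm even}$ be the sums of $2^{-|S|}\widehat f(S)^2$ over the non-empty sets of odd and of even size, respectively.

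Put $z_i=1-x_i-y_i$. Any two of the strings $x,y,z$ have joint law $\mu^{\otimes n}$. Since $ab+bc+ca\ge-1$ on $[-1,1]^3$, we get $\Ex[f(x)f(y)]\ge-1/3$. This inequality and Parseval's identity give, respectively,
\[
W_{\rm odd}-W_{\rm even}-\widehat f(\emptyset)^2\le\tfrac13
\qquad\text{and}\qquad
\widehat f(\emptyset)^2+2W_{\rm odd}+4W_{\rm even}\le1 .
\]
Adding them yields $W_{\rm odd}+W_{\rm even}\le4/9$. The same holds for $g$, and Cauchy--Schwarz proves the first claim. The second follows from \eqref{eq:cov}, since $0.49-0.04-0.0016>4/9$.
\end{proof}

\section{Open Questions}\label{sec:open}

The exponent in Theorem~\ref{thm:general} grows with $s$ and $D$. Is there an absolute exponent for all sources with three or more players? Theorem~\ref{thm:quad} gives one when $\rho(\mu)<1$. Its correction channels can violate the exact relations that more general sources impose, so a different idea seems to be needed.

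For two players, the best exponent of $1/\delta$ in a bound that is uniform over sources with $\alpha$ bounded below lies between $1/2$ and $2$. We do not know its value. The source in Proposition~\ref{prop:lower} varies with $\delta$, and we have not proved a polynomial lower bound for a single fixed source.

Our algorithm needs a gap, and it does not decide whether a given target lies exactly in $\calS$. Finally, for the source in Proposition~\ref{prop:example}, the largest $\gamma$ for which $\DSBS(\gamma)$ is simulable lies between Witsenhausen's $1/3$ and $4/9$. It would be interesting to determine it.

\end{document}
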